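\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\init}{\operatorname{in}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{An auxiliary polynomial technique for the hyperbolicity of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we give a short proof that a general hypersurface of large degree in $\PP^n$ is Brody hyperbolic, as is its complement. The proof uses one dimension count, Gauss's lemma, and classical function theory in one variable. It recovers the hyperbolicity theorems of Riedl and Yang with no input from the Green-Griffiths-Lang Conjecture, and it gives a degree bound of order $n^2\log^2 n$.
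\end{abstract}

\section{Introduction}
In this paper, we apply the method of auxiliary polynomials to the Kobayashi Conjecture. An entire curve is a nonconstant holomorphic map from $\CC$, and a variety with no entire curves is called Brody hyperbolic. Throughout, ``general'' refers to a nonempty Zariski open set.

\begin{conjecture}[Kobayashi Conjecture \cite{K}]
\label{conj-K}
If $d$ is large compared to $n$, then both $X$ and $\PP^n\setminus X$ are Brody hyperbolic for a general hypersurface $X\subset\PP^n$ of degree $d$.
\end{conjecture}

The statement for $X$ was proved by Siu \cite{Siu} and by Brotbek \cite{Brotbek}, whose Wronskian argument was simplified by Demailly \cite{Dem} and extended to complements by Brotbek and Deng \cite{BD}. Riedl and Yang \cite{RY} used a Grassmannian technique to reduce both statements to results on jet differentials in about twice the dimension, which had been obtained in work on the Green-Griffiths-Lang Conjecture \cite{DMR,Dar,Dem}. The reduction is short, but those results require jet towers, Morse inequalities, long intersection computations and slanted vector fields. The same reduction underlies the bound $16(2n-3)^3(10n-11)$ of B\'erczi and Kirwan \cite{BK} and Cadorel's simpler proof of a bound of order $n^5$ \cite{Cad}. We prove the following directly.

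\begin{theorem}
\label{thm-main}
Let $n\geq 1$ and $\sqrt d\geq (n+1)\log_2(6d)$. If $X\subset\PP^n$ is a general hypersurface of degree $d$, then $X$ and $\PP^n\setminus X$ are Brody hyperbolic. For $n\geq2$, this applies to every $d\geq 64(n+1)^3$.
\end{theorem}

In particular, we recover Theorems 1.3 and 1.4 of \cite{RY}.

\begin{corollary}[Riedl and Yang]
\label{cor-RY}
Put $d_3=7316$ and
\[ d_l=\left\lfloor \frac{l^4}{3}\bigl(l\log(l\log(24l))\bigr)^l\right\rfloor \quad\text{for } l\geq4, \]
and let $X\subset\PP^n$ be general of degree $d$. If $n\geq3$ and $d\geq d_{2n-3}$, then $X$ is Brody hyperbolic. If $d\geq(10n)^2(2n)^{2n}$, then $\PP^n\setminus X$ is Brody hyperbolic.
\end{corollary}

The bound in Theorem \ref{thm-main} is asymptotic to $4n^2(\log_2n)^2$, which grows more slowly than the earlier bounds we know for a Zariski open set. Much better bounds are available in low dimension \cite{CHLX}. Guo, Hou and Xie \cite{GHX} have recently obtained the sharp linear bounds for large $n$ by a considerably longer analytic argument. Their conclusion holds for almost every hypersurface, so it neither implies nor follows from ours.

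Our proof has the shape of the Thue-Siegel method. By counting parameters, we find a differential polynomial $Q$ of order $k\approx n\log_2 d$ and of some degree $m$ which vanishes to order greater than $m/k$ on the jets along which the equation $F$ of $X$ is constant. Given an entire curve, we expand $Q$ about the curve, letting $F$ vary as well, and take the first nonzero term. Its coefficients have degree at most $m$ in the jet of the curve, so they grow slowly. The high order of vanishing forces them to grow quickly, which is a contradiction.

Several ingredients have precedents. Siu \cite{Siu} constructs jet differentials by counting parameters, after eliminating the derivatives of one coordinate as we do. Differentiating in the coefficients of $F$ is also his idea, inspired by Clemens, Ein and Voisin, and the number of differentiations is bounded by a degree in \cite{DMR}. The closest relative of our growth comparison is in \cite[Section 2.1]{GHX}. There too a height obtained by varying $F$ is bounded from both sides, and the lower bound uses a pencil and the additivity of heights. What differs here is that $Q$ vanishes on the jets of \emph{all} curves in $X$. We use only its multiplicity in the ambient space, which is at most $m$ at every jet, so there is no base locus to control.

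The paper is organized as follows. Section \ref{sec-technique} constructs $Q$ and proves the lower bound for growth. Section \ref{sec-hyp} combines them to prove Theorem \ref{thm-main} and Corollary \ref{cor-RY}. Section \ref{sec-sections}, which is independent of the rest, gives a brief new proof of the codimension estimate behind the other applications in \cite{RY}.

\section{The Technique}
\label{sec-technique}
We begin with notation. Fix positive integers $n$, $d$ and $k$. Let $\bF$ be the form of degree $d$ in $z=(z_0,\dots,z_n)$ with indeterminate coefficients $c$. Introduce jet variables $z_i^{(j)}$ for $0\leq j\leq k$, with $z_i^{(0)}=z_i$, and give $z_i^{(j)}$ \emph{degree} $1$ and \emph{weight} $j$. For $1\leq j\leq k$, let $u_j$ be the $j$th derivative of $\bF(z)$, computed by the chain rule with $c$ constant. It has degree $d$ and weight $j$.

\begin{proposition}
\label{prop-Q}
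Put $N=(n+1)k$ and suppose that
\begin{equation}
\label{eq-count}
\binom{2k}{k}>(2d)^n(k+1)^{n+1}\binom{N+n}{n}.
\end{equation}
Let $\Delta$ be one of the partial derivatives $\partial\bF/\partial z_i$. Then there is a nonzero $Q\in\CC[c][z_i^{(j)}]$, homogeneous of some degree $m\geq1$ in the jet variables, such that
\[ \Delta^eQ\in(u_1,\dots,u_k)^a \]
for some integers $e\geq0$ and $a>m/k$.
\end{proposition}

\begin{proof}
We may take $\Delta=\partial\bF/\partial z_0$, work over the field $\CC(c)$, and clear denominators at the end. Let $S$ be the algebra generated by $z_0,\dots,z_n$ and the $N$ elements
\begin{equation}
\label{eq-gens}
z_1^{(j)},\dots,z_n^{(j)},\ u_j\qquad(1\leq j\leq k).
\end{equation}
We have $u_j=\sum_i(\partial\bF/\partial z_i)z_i^{(j)}+R_j$, where each term of $R_j$ contains at least two derivatives, of orders adding up to $j$. So the generators of $S$ are algebraically independent. Multiplying this identity by $\Delta^{2j-2}$ shows by induction that $\Delta^{2j-1}z_0^{(j)}\in S$ for $j\geq 1$.

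Let $V_M$ be the span of the monomials in the jet variables whose degree and weight add up to $M$. Each $Q\in V_M$ then has a unique expansion
\[ \Delta^{2M}Q=\sum_\nu q_\nu(z)\,\nu, \]
where $\nu$ runs over the monomials in \eqref{eq-gens}. By homogeneity, $q_\nu$ is a form of degree $(2d-1)M-\deg\nu-\wt\nu\leq2dM$. Write $\ord\nu$ for the number of factors $u_j$ in $\nu$, and impose the linear conditions
\begin{equation}
\label{eq-conditions}
q_\nu=0\quad\text{whenever}\quad\wt\nu+k\ord\nu\leq M.
\end{equation}

The number of nonnegative integer solutions of $w_1b_1+\dots+w_pb_p\leq M$ is asymptotic to $M^p/(p!\,w_1\cdots w_p)$ as $M\to\infty$. A monomial of $V_M$ is determined by the exponents of the $N+n$ variables other than $z_0$, and $z_i^{(j)}$ contributes $j+1$ to $M$. Hence
\[ \dim V_M\sim\frac{M^{N+n}}{(N+n)!\,((k+1)!)^{n+1}}. \]
In \eqref{eq-conditions}, $z_i^{(j)}$ contributes $j$ and $u_j$ contributes $j+k$. Each $q_\nu$ has at most $\binom{2dM+n}{n}$ coefficients, so the number of conditions is at most
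\[ (1+o(1))\,\frac{(2dM)^n}{n!}\cdot\frac{M^N}{N!\,(k!)^{n+1}\binom{2k}{k}}. \]
By \eqref{eq-count}, there is a nonzero solution for large $M$. Let $Q$ be a nonzero homogeneous component of it, of degree $m$ say. Every $\nu$ occurring in $\Delta^{2M}Q$ has weight $M-m$, so \eqref{eq-conditions} gives $\ord\nu>m/k$.
\end{proof}

Next we recall how growth is measured; see \cite{Hay,Lang}. Let $K$ be the field of meromorphic functions on $\CC$. Write $\|\cdot\|$ for the maximum norm and $\av$ for the average over the circle $|t|=r$. All estimates are as $r\to\infty$. A nonzero tuple $\phi$ of elements of $K$ can be scaled by an element of $K^*$ so that it is \emph{reduced}, meaning that its entries are entire with no common zero. Its \emph{height}, or Cartan characteristic, is then the function of $r$ given by
\[ T(\phi)=\av\log\|\phi\|-\log\|\phi(0)\|\geq0. \]
For $x\in K$ we put $T(x)=T(1,x)$, which is the Nevanlinna characteristic up to $O(1)$. The norm and height of a polynomial over $K$ are those of its tuple of coefficients. We need three elementary facts.

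\begin{enumerate}
\item[(H1)] If $\phi$ has entire entries, then $T(\phi)\leq\av\log\|\phi\|+O(1)$. This is Jensen's formula for their common factor. In particular, a nonzero subtuple of any $\phi$ has height at most $T(\phi)+O(1)$.
\item[(H2)] (Gauss's lemma.) For nonzero polynomials over $K$ in any number of variables, $T(\Phi\Psi)=T(\Phi)+T(\Psi)+O(1)$. Indeed, a product of reduced polynomials is reduced, and by compactness $\|AB\|/(\|A\|\|B\|)$ lies between two positive constants for nonzero complex polynomials $A,B$ of bounded degree.
\item[(H3)] $T(1,x_1,\dots,x_n)\leq\sum_iT(x_i)+O(1)$. This follows from (H1) and (H2) applied to $\prod_i(1+x_iY_i)$.
\end{enumerate}

Let $g(Y)=g_0+g_1Y+\dots+g_dY^d$ have indeterminate coefficients, and let $\partial=\partial/\partial Y$. For $x\in K$, the linear forms $g(x),\partial g(x),\dots,\partial^dg(x)$ are a system of coordinates for $K[g_0,\dots,g_d]$. For $0\leq k\leq d$, consider the ideal
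\[ \pp_{d,k}=\bigl(g(x),\partial g(x),\dots,\partial^kg(x)\bigr). \]

\begin{proposition}
\label{prop-height}
If $\Phi\in\pp_{d,k}^a$ is nonzero and has degree at most $m$, then
\[ T(\Phi)\geq\bigl(a(d-k)-km\bigr)T(x)-O(1). \]
\end{proposition}

\begin{proof}
We use induction on $k\geq0$. Write $\Phi=g(x)^b\Psi$ with $\Psi$ not divisible by $g(x)$. The linear form $g(x)$ has coefficients $1,x,\dots,x^d$, so (H2) gives
\[ T(\Phi)=bd\,T(x)+T(\Psi)+O(1). \]
This finishes the proof if $b\geq a$, which is always the case when $k=0$.

Otherwise $\Psi\in\pp_{d,k}^{a-b}$, as one sees in the coordinates $\partial^jg(x)$. Restrict $\Psi$ to the hyperplane $g(x)=0$ by putting $g=(Y-x)h$ with $\deg h\leq d-1$. The result is a nonzero polynomial $\Psi_1$ in the coefficients of $h$. Since $\partial^jg(x)$ becomes $j\,\partial^{j-1}h(x)$, it lies in $\pp_{d-1,k-1}^{a-b}$. Scale $\Psi$ to be reduced and write $x=\alpha/\beta$ with $(\alpha,\beta)$ reduced. Then $\beta^m\Psi_1$ has entire coefficients of size $O(\|\Psi\|\,\|(\alpha,\beta)\|^m)$. By (H1) and induction,
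\[ T(\Psi)+mT(x)+O(1)\geq T(\Psi_1)\geq\bigl((a-b)(d-k)-(k-1)m\bigr)T(x)-O(1). \]
The two displays give the result.
\end{proof}

\section{Hyperbolicity}
\label{sec-hyp}
We use the following classical results. The first is Brody's lemma \cite{Brody}, and the others can be found in \cite{Hay}.

\begin{enumerate}
\item[(C1)] A projective variety containing an entire curve contains one with bounded Fubini-Study derivative, and hence with height $O(r^2)$.
\item[(C2)] An effective divisor on $\CC$ whose counting function grows polynomially is the divisor of an entire function of finite order (a canonical product).
\item[(C3)] If $x\in K$ is not a rational function, then $\log r=o(T(x))$.
\item[(C4)] (Lemma on the logarithmic derivative.) For $x\in K^*$ and $j\geq1$, we have $\av\log^+|x^{(j)}/x|=O(\log^+T(x)+\log r)$ for $r$ outside a set of finite measure.
\end{enumerate}

From now on, $r$ tends to infinity outside a set of finite measure. For a holomorphic map $\zeta:\CC\to\CC^{n+1}$, let $J\zeta$ be the tuple of all $\zeta_i^{(j)}$ with $0\leq j\leq k$. The following standard normalization lets us treat a hypersurface and its complement together.

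\begin{lemma}
\label{lem-lift}
Suppose that $X=\{F=0\}$ or $\PP^n\setminus X$ contains an entire curve. Then there is a holomorphic map $\zeta:\CC\to\CC^{n+1}\setminus\{0\}$ such that $F(\zeta)$ is constant, $T(\zeta)\to\infty$, and
\[ \av\log\|J\zeta\|\leq(1+o(1))T(\zeta). \]
\end{lemma}

\begin{proof}
Let $\zeta$ be a reduced lift of the curve. If the curve is in $X$, we may assume $T(\zeta)=O(r^2)$ by (C1). In either case, if the curve is given by rational functions, we precompose it with $e^t$, after which its height is $O(r)$. So we may also assume $\log r=o(T(\zeta))$, by (C3).

If the curve avoids $X$, divide $\zeta$ by a $d$th root of $F(\zeta)$, so that $F(\zeta)=1$. Then $\|\zeta\|$ is bounded away from zero, and $T(\zeta_i)\leq T(\zeta)+O(1)$ for all $i$. If the curve is in $X$, pick $l$ with $\zeta_l\neq0$. By Jensen's formula the zeros of $\zeta_l$ have counting function $O(r^2)$. By (C2), we can multiply $\zeta$ by a nowhere vanishing entire function so that $\zeta_l$ has finite order. Then every $\zeta_i=(\zeta_i/\zeta_l)\zeta_l$ has finite order.

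In both cases (C4) gives $\av\log^+|\zeta_i^{(j)}/\zeta_i|=o(T(\zeta))$ whenever $\zeta_i\neq0$, and the estimate follows.
\end{proof}

\begin{theorem}
\label{thm-k}
Suppose that $k$ satisfies \eqref{eq-count} and $d\geq k(k+n+1)$. Then a general hypersurface of degree $d$ in $\PP^n$ and its complement are Brody hyperbolic.
\end{theorem}

\begin{proof}
Proposition \ref{prop-Q} gives one polynomial for each partial derivative of $\bF$. Let $F$ be any form defining a smooth hypersurface such that none of these $n+1$ polynomials becomes identically zero when $\bF$ is specialized to $F$. This is a nonempty Zariski open condition.

Suppose the conclusion fails for $F$, and take $\zeta$ as in Lemma \ref{lem-lift}. By smoothness, some partial derivative of $F$ is not identically zero along $\zeta$. Let $\Delta$, $Q$, $m$ and $a$ be the corresponding data, and choose a complex vector $y$ of values of the jet variables with $Q(y;F)\neq0$. Number the coordinates so that $\zeta_0\neq0$. We claim that each $x=\zeta_i/\zeta_0$ with $1\leq i\leq n$ satisfies
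\begin{equation}
\label{eq-claim}
\bigl(a(d-k)-km\bigr)T(x)\leq(m+o(1))T(\zeta).
\end{equation}
Since $a>m/k$ and $d-k\geq k(k+n)$, the coefficient on the left is greater than $nm$. Summing \eqref{eq-claim} over $i$ therefore contradicts (H3).

To prove the claim, we may assume that $x$ is not constant. We move the jet in the direction $y$ and move $F$ by a binary form, substituting
\[ J\zeta+sy\ \text{ for the jet variables},\qquad F+z_0^d\,g(z_i/z_0)\ \text{ for }\bF, \]
where $s$ is a new indeterminate. This turns $Q$ and $u_j$ into polynomials $P$ and $U_j$ in $K[s,g_0,\dots,g_d]$. It turns $\Delta$ into a polynomial with nonzero constant term. Hence
\[ P\in(U_1,\dots,U_k)^a\quad\text{in }K[[s,g_0,\dots,g_d]]. \]
Because $F(\zeta)$ is constant, $U_j$ is congruent modulo $s$ to the linear form
\[ \ell_j=\sum_{l=0}^dg_l\,(\zeta_0^dx^l)^{(j)}. \]
By the chain rule, $\ell_j$ is $\zeta_0^d(x')^j\partial^jg(x)$ plus a $K$-linear combination of the $\partial^lg(x)$ with $l<j$. So $\ell_1,\dots,\ell_k$ are linearly independent and lie in $\pp_{d,k}$.

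Grade the variables by giving each $g_l$ grade $1$ and $s$ grade $1+\frac1{2m}$. Let $\init(P)$ be the part of $P$ of lowest grade. The monomial $s^m$ occurs in $P$ with coefficient $Q(y;F)\neq0$. Thus $\init(P)$ is nonzero of grade at most $m+\frac12$, and so of degree at most $m$.

Complete $\ell_1,\dots,\ell_k$ to a basis of the linear forms in the $g_l$. Let $\tau$ be the automorphism of the power series ring that sends $\ell_j$ to $U_j$ and fixes $s$ and the other basis elements. It changes each monomial only by terms of higher grade, and $\tau^{-1}(P)$ lies in the graded ideal $(\ell_1,\dots,\ell_k)^a$. Therefore
\[ \init(P)=\init(\tau^{-1}(P))\in(\ell_1,\dots,\ell_k)^a. \]
Choose $b$ such that the coefficient $\Phi\in K[g_0,\dots,g_d]$ of $s^b$ in $\init(P)$ is nonzero. Then $\Phi\in\pp_{d,k}^a$ and $\deg\Phi\leq m$. The coefficients of $\Phi$ are homogeneous complex polynomials of degree $m-b$ in $J\zeta$, so $T(\Phi)\leq(m+o(1))T(\zeta)$ by (H1) and Lemma \ref{lem-lift}. Proposition \ref{prop-height} now gives \eqref{eq-claim}.
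\end{proof}

It remains to choose $k$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $k=\lceil(n+1)\log_2(3d)\rceil$. Then
\[ k+\tfrac{n+1}{2}\leq(n+1)\log_2(6d)\leq\sqrt d, \]
so $k(k+n+1)\leq d$ and $(k+1)^2\leq d$. Since $(n+1)^n/n!=\prod_{i=1}^n(1+1/i)^i<3^n$, we have $\binom{N+n}{n}<3^n(k+1)^n$. The right side of \eqref{eq-count} is thus less than
\[ (6d)^n(k+1)^{2n+1}\leq\frac{6^nd^{2n+1}}{k+1}<\frac{(3d)^{2n+2}}{2k+1}\leq\frac{4^k}{2k+1}\leq\binom{2k}{k}, \]
and Theorem \ref{thm-k} applies.

For the last sentence of the theorem, $\sqrt d/\log_2(6d)$ is increasing for $d\geq2$, so it is enough to check $d=64(n+1)^3$. There the hypothesis reads $8\sqrt{n+1}-3\log_2(n+1)\geq\log_2384$. The left side is increasing for $n\geq2$ and exceeds $9$ at $n=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-RY}]
For $n=3$ we have $7316>64\cdot4^3$. For $n\geq4$, put $l=2n-3\geq n+1\geq5$. Then $d_l\geq l^{l+3}\geq64\,l^3\geq64(n+1)^3$. For complements, $(10n)^2(2n)^{2n}\geq64(n+1)^3$ when $n\geq2$, and the case $n=1$ is Picard's theorem.
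\end{proof}

\section{Hyperplane sections}
\label{sec-sections}
The proof above does not use the Grassmannian technique. Since Riedl and Yang also apply that technique to $0$-cycles and Seshadri constants, we record a direct proof of the estimate it provides. The key fact, that the ideal of a point is generated by linear forms, is familiar from the variational arguments of Clemens, Ein and Voisin.

Fix a multidegree, and let $\uU_n$ be the variety of pairs $(p,X)$, where $X\subset\PP^n$ is a complete intersection of that multidegree and $p\in X$. A parameterized hyperplane section of a pair in $\uU_{n+1}$ is its preimage under a linear embedding $\PP^n\to\PP^{n+1}$ through the marked point.

\begin{theorem}
\label{thm-sections}
Let $Z\subset\uU_n$ be irreducible and locally closed, and let $Z'\subset\uU_{n+1}$ be the set of pairs having a parameterized hyperplane section in $Z$. Then either $Z'$ is dense or $\codim Z'<\codim Z$.
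\end{theorem}

\begin{proof}
Take affine coordinates $x_1,\dots,x_n$ centered at the marked point of some member of $Z$. Let $A_n$ be the vector space of tuples of polynomials in these coordinates that vanish at the origin and have degrees bounded by the multidegree. A dense open subset of $A_n$ maps onto the fiber of $\uU_n\to\PP^n$ over the origin, with fibers of constant dimension. So there is an irreducible closed $W\subset A_n$ with $\codim W\leq\codim Z$ whose general point defines a member of $Z$. Let $W'\subset A_{n+1}$ be the closure of the set of tuples defining members of $Z'$. Since $Z'$ is constructible and invariant under projective transformations, $W'$ is $GL_{n+1}$-invariant and $\codim W'=\codim Z'$.

Let $\pi:A_{n+1}\to A_n$ be the linear surjection given by $x_{n+1}=0$. Then $\pi^{-1}(W)\subset W'$. If $\codim Z'\geq\codim Z$, then $\pi^{-1}(W)$ is a component of $W'$, so the connected group $GL_{n+1}$ preserves it. It is stable under adding tuples divisible by $x_{n+1}$, and hence under adding tuples divisible by any $x_i$. These tuples span $A_{n+1}$, so $W'=A_{n+1}$ and $Z'$ is dense.
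\end{proof}

Now let $Z_n\subset\uU_n$ be countable unions of locally closed subvarieties, such that every pair with a parameterized hyperplane section in $Z_n$ lies in $Z_{n+1}$. If $\codim Z_{m-1}\geq1$, then Theorem \ref{thm-sections}, applied to each irreducible piece, gives $\codim Z_{m-c}\geq c$ by induction on $c$. The same holds if we restrict to smooth complete intersections, because $Z'$ is irreducible and, by Bertini's theorem, has a smooth member whenever $Z$ does. This proves \cite[Theorem 2.3]{RY} in both settings in which it is used there.

\end{document}
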